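\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[textwidth=400pt,textheight=615pt,hmarginratio=1:1,vmarginratio=1:1]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{otherth}{Theorem}
\renewcommand{\theotherth}{\Alph{otherth}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Bn}{\mathbb{B}_n}
\newcommand{\Bd}{\mathbb{B}_d}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\begin{document}

\title{Carleson measures and Hardy spaces on domains of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Hardy space theory of the unit ball does not extend to pseudoconvex domains of finite type in $\C^n$, $n\ge 3$. On the domain $|x|^{26}+|y^2-x^6|^2+|w|^2<1$, no two Hardy spaces have the same Carleson measures, weak factorization fails for all exponents, the Szeg\H{o} and Bergman projections are bounded on $L^p$ only for $p=2$, the Blaschke condition does not characterize the zero sets of the Nevanlinna class, and the $\db$-equation has no bounded solution for some H\"older continuous datum.
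\end{abstract}

\maketitle

\section{Introduction}

Carleson's description \cite{Car} of the measures $\mu$ for which the Hardy space $H^p$ of the disk embeds into $L^p(\mu)$ was extended to the unit ball $\Bn$, and to targets $L^q(\mu)$, through the work of H\"ormander, Duren and Luecking \cite{H,Du,Lue}. Lv and Pau \cite{LP} completed the picture by describing the embeddings of $H^p(\Bn)$ into the tent spaces $T^q_s(\mu)$, a scale that contains $L^q(\mu)=T^q_q(\mu)$. In all these theorems the condition on $\mu$ involves only the ratios of the exponents. In particular, the spaces $H^p(\Bn)$ all have the same Carleson measures.

In the disk this is explained by the Riesz factorization, and so ultimately by Blaschke products. The ball has no such factorization \cite{Gow}, but it has good substitutes. These are the weak factorization of Coifman, Rochberg and Weiss \cite{CRW}, the $L^p$-boundedness of the Szeg\H{o} and Bergman projections, the Henkin--Skoda theorem on zero sets, and bounded solutions of the $\db$-equation. Much of this theory has been carried over to strongly pseudoconvex domains, to pseudoconvex domains of finite type in $\C^2$, and to convex domains of finite type. The long-standing question is whether it holds on every smoothly bounded pseudoconvex domain of finite type in the sense of D'Angelo \cite{DA}. We answer it in the negative for the Carleson embedding theorem and for each of the four substitutes, in every dimension $n\ge3$, with one explicit domain. We are not aware of an earlier counterexample of finite type to any of them.

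Fix integers $n\ge3$, $m\ge2$ and $b>2m$, and put $d=n-2$. We write points of $\C^n$ as $(z,w)$, with $z=(x,y)\in\C^2$ and $w\in\C^d$. Let
\[
P(z)=|x|^{2b}+|y^2-x^{2m}|^2,\qquad
\Omega=\big\{(z,w): P(z)+|w|^2<1\big\}.
\]
This is a bounded pseudoconvex domain of finite type with real-analytic boundary (see Section \ref{S-p}). All the failures listed above occur for $m=3$ and $b=13$. Let $\Omega_\varepsilon=\{P(z)+|w|^2<1-\varepsilon\}$. For $0<p<\infty$, a holomorphic function $f$ on $\Omega$ belongs to the Hardy space $H^p(\Omega)$ if
\[
\|f\|_{H^p}^p=\sup_{0<\varepsilon<1/2}\int_{\partial\Omega_\varepsilon}|f|^p\,d\sigma<\infty,
\]
where $\sigma$ is surface measure. The Nevanlinna class $\mathcal N(\Omega)$ is defined in the same way with $\log^+|f|$ in place of $|f|^p$. The Bergman space $A^p(\Omega)$ consists of the holomorphic functions in $L^p(\Omega,dV)$, where $dV$ is Lebesgue measure.

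Let $\mathcal C(p,q)$ be the class of positive Borel measures $\mu$ on $\Omega$ for which the embedding $H^p(\Omega)\to L^q(\mu)$ is bounded. Taking powers of functions, as in \cite{LP}, shows on any domain that $\mathcal C(p,q)\subset\mathcal C(jp,jq)$ for each positive integer $j$. Our first result shows that on $\Omega$ these classes depend on arithmetic properties of $p$. We call $p$ \emph{critical} if $(2m-2)/p$ is an integer. Thus $p=1$ and $p=2$ are always critical.

\begin{theorem}\label{MT1}
Let $0<\lambda,p_1,p_2<\infty$. Suppose either that $p_2<p_1$, or that $p_2$ is critical and $p_1$ is not. Then there is a finite discrete measure which belongs to $\mathcal C(p_1,\lambda p_1)$ but not to $\mathcal C(p_2,\lambda p_2)$.
\end{theorem}

So no two of the spaces $H^p(\Omega)$ have the same Carleson measures, and the classes are not even nested. For $m=3$, some Carleson measure for $H^{3/2}$ is not one for $H^2$, and conversely. Since $\lambda$ is arbitrary, neither of the two main theorems of \cite{LP} has an analogue on $\Omega$, whatever boxes and approach regions one uses.

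Weak factorization is known for Hardy spaces with exponent at most one on the ball, on strongly pseudoconvex domains and on convex domains of finite type \cite{CRW,KL,GP}. For Bergman spaces and holomorphic tent spaces on the ball, see \cite{PZ,CL}. On $\Omega$ it fails for every choice of exponents.

\begin{theorem}\label{MT2}
Let $0<p,q<\infty$ and $1/r=1/p+1/q$. There is a function $f\in H^r(\Omega)$ which has no representation
\[
f=\sum_{i=1}^\infty g_ih_i\qquad\text{with}\qquad \sum_{i=1}^\infty\|g_i\|_{H^p}\|h_i\|_{H^q}<\infty.
\]
\end{theorem}

Theorems \ref{MT1} and \ref{MT2} also hold for the Bergman spaces $A^p(\Omega)$, and we prove both versions together.

The Szeg\H{o} and Bergman projections are the orthogonal projections of $L^2(\partial\Omega,\sigma)$ onto the boundary values of $H^2(\Omega)$, and of $L^2(\Omega)$ onto $A^2(\Omega)$. They are bounded on $L^p$ for all $1<p<\infty$ on strongly pseudoconvex domains \cite{PS}, and on finite type domains that lie in $\C^2$ \cite{NRSW}, are convex \cite{MS1,MS2}, or have locally diagonalizable Levi form \cite{CD}. The smooth pseudoconvex counterexamples we know of, such as the worm domains of \cite{BS}, have infinite type. We refer to \cite{Ze} for a survey.

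\begin{theorem}\label{MT3}
Let $1<p<\infty$ with $p\ne2$. Neither the Szeg\H{o} projection nor the Bergman projection of $\Omega$ is bounded on $L^p$. In fact, there is $q<p$ such that neither is bounded from $L^p$ to $L^q$.
\end{theorem}

The zero set $Z$ of a function in $\mathcal N(\Omega)$ satisfies the Blaschke condition
\begin{equation}\label{Bl}
\int_Z\dist(\zeta,\partial\Omega)\,d\mathcal H^{2n-2}(\zeta)<\infty,
\end{equation}
where $\mathcal H^{2n-2}$ is Hausdorff measure. Up to a topological obstruction, which is absent on contractible domains, the converse holds on strongly pseudoconvex domains \cite{He,Sk}, on finite type domains in $\C^2$ \cite{CNS}, and on convex domains of finite type \cite{Cu,DM}. The domain $\Omega$ is contractible.

\begin{theorem}\label{MT4}
There is a complex hypersurface $Z\subset\Omega$ which satisfies \eqref{Bl} but is not the zero divisor of any function in $\mathcal N(\Omega)$.
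\end{theorem}

Finally, sup-norm estimates for $\db$ hold on finite type domains in $\C^2$ \cite{FK} and on convex domains of finite type \cite{DFF}. Sibony \cite{Si} and Forn\ae ss and Sibony \cite{FS} constructed smooth pseudoconvex domains of infinite type on which sup-norm and $L^p$ estimates fail.

\begin{theorem}\label{MT5}
Let $2<p\le\infty$, and suppose that
\begin{equation}\label{cond}
(m-1)\Big(1-\frac2p\Big)\Big(1-\frac{2m}{b}\Big)>1.
\end{equation}
Then there is a $\db$-closed $(0,1)$-form $\omega$ with coefficients in $L^p(\Omega)$ such that $\db u=\omega$ has no solution in $L^p(\Omega)$. When $p=\infty$, the form can be chosen H\"older continuous on $\overline\Omega$.
\end{theorem}

For each $p>2$, condition \eqref{cond} holds for suitable $m$ and $b$. For $p=\infty$ it holds with $m=3$ and $b=13$. We point out that sup-norm estimates on all bounded pseudoconvex domains in $\C^3$ with real-analytic boundary are asserted in \cite{GSS}. As we understand that statement, Theorem \ref{MT5} contradicts it. The proof for $p=\infty$ in Section \ref{s6} is a short direct computation, independent of the integral estimates used elsewhere.

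The five theorems have a common source. Near the boundary points with $z=0$, the section of $\Omega$ at depth $1/k$ contains a thin tube around the curve $y=x^m$. The tube lies over an annulus $\rho<|x|<R$ for which $R/\rho$ is a positive power of $k$, and its cross-section has area proportional to $|x|^{-2m}$. The function $|x^j|^p$ therefore has its mass at the inner end of the tube if $jp<2m-2$, and at the outer end if $jp>2m-2$. These two ends are far apart, and which of them a given monomial occupies depends on $p$.

Several ingredients have precedents. Long thin sections also cause the logarithmic growth of the Bergman kernel in Herbort's example \cite{Her}. Testing a projection on one monomial is a standard device on Reinhardt domains \cite{Ze}. Localizing a $\db$-problem near the boundary by means of an extra variable goes back to \cite{Si}, and obstructions to $\db$ on singular curves are studied in \cite{FG}. Theorem \ref{MT4} transplants Lindel\"of's phenomenon for entire functions of integer order \cite{Le}.

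We write $A\lesssim B$ if $A\le CB$, and $A\asymp B$ if $A\lesssim B\lesssim A$. The constant may depend on $\Omega$ and on fixed exponents, but never on the large parameter $k$.

Section \ref{S-p} contains the integral estimates. Theorems \ref{MT1} and \ref{MT2} are proved in Section \ref{s3}, from a sharp estimate for point evaluations. Theorems \ref{MT3}, \ref{MT4} and \ref{MT5} are proved in Sections \ref{s4}, \ref{s5} and \ref{s6}, which can be read independently of one another.

\section{Some preliminaries}\label{S-p}

\subsection{The domain and its symmetries}
The function $P(z)+|w|^2$ is the squared norm of the polynomial map $(x^b,\,y^2-x^{2m},\,w)$, so it is plurisubharmonic. Under the dilations $(x,y,w)\mapsto(tx,t^my,tw)$, $t>0$, its three terms are multiplied by $t^{2b}$, $t^{4m}$ and $t^2$. Hence its gradient vanishes only at the origin, and $\Omega$ is a contractible pseudoconvex domain with real-analytic boundary. It is clearly bounded. Bounded domains with real-analytic boundary have finite type \cite{DF,DA}.

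The group $G=\T\times\{\pm1\}\times\T^d$ acts on $\C^n$ by the unitary maps
\[
g(x,y,w)=(\xi x,\ \pm\xi^my,\ \eta_1w_1,\dots,\eta_dw_d),\qquad g=(\xi,\pm1,\eta).
\]
These maps preserve $\Omega$ and each $\Omega_\varepsilon$. Let $dg$ be the normalized Haar measure of $G$.

\begin{lemma}\label{L-char}
Let $h$ be holomorphic on $\Omega$, and let $0\le j<2m$ and $l\ge0$ be integers. Then
\[
\int_Gh(g\zeta)\,\xi^{-j}\eta_1^{-l}\,dg=c\,x^jw_1^l,\qquad \zeta=(x,y,w)\in\Omega,
\]
for some constant $c$. If $j<0$, the integral vanishes.
\end{lemma}

\begin{proof}
The integral is holomorphic on $\Omega$. A term $x^iy^{i'}w^\alpha$ of the Taylor series of $h$ at the origin survives the integration only if $i'$ is even, $i+mi'=j$ and $\alpha=(l,0,\dots,0)$. This is impossible for $j<0$, and it forces $i'=0$ for $0\le j<2m$.
\end{proof}

\subsection{Slices}
To treat Hardy and Bergman spaces together, we let $X^p$ stand for either $H^p$ or $A^p$, with quasinorm $\|\cdot\|_p$. In the Hardy case we put $\nu=d$, and $\tau$, $\tau_0$ are the surface measures of $\partial\Omega$ and $\partial\Bd$. In the Bergman case we put $\nu=d+1$, and $\tau$, $\tau_0$ are Lebesgue measure on $\Omega$ and $\Bd$.

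For $P(z)<1$, let $\ell(z)=\sqrt{1-P(z)}$ and $f_z(w)=f(z,\ell(z)w)$. For every Borel function $F\ge0$,
\begin{equation}\label{slice1}
\int F\,d\tau\asymp\int_{\{P<1\}}\Big(\int F_z\,d\tau_0\Big)\ell(z)^{2\nu-2}\,dV(z).
\end{equation}
In the Bergman case this is Fubini's theorem. In the Hardy case, use polar coordinates in $w$: surface measure divided by the length of the gradient of $P+|w|^2$ is a constant multiple of $\ell^{2d-2}\,d\tau_0\,dV(z)$. The same formula holds on each $\partial\Omega_\varepsilon$, and integral means increase with the radius. By monotone convergence, for holomorphic $f$ we get
\begin{equation}\label{slice2}
\|f\|_p^p\asymp\int_{\{P<1\}}\|f_z\|^p_{X^p(\Bd)}\,\ell(z)^{2\nu-2}\,dV(z).
\end{equation}
In particular, $\|f\|_p^p\asymp\int|f|^p\,d\tau$ if $f$ is holomorphic near $\overline\Omega$.

On the slices we use the following standard estimates \cite[Chapters 1, 2 and 4]{Zhu}.

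\begin{otherth}\label{TA}
Let $0<p<\infty$.
\begin{itemize}
\item[(i)] $|f(w)|^p\lesssim(1-|w|)^{-\nu}\|f\|^p_{X^p(\Bd)}$ for $f\in X^p(\Bd)$ and $w\in\Bd$.
\item[(ii)] $\int|w_1|^{s}\,d\tau_0\asymp s^{1-\nu}$ for $s\ge1$.
\item[(iii)] For fixed $s>\nu$, $\int|1-tw_1|^{-s}\,d\tau_0\lesssim(1-t)^{\nu-s}$ for $0\le t<1$.
\end{itemize}
\end{otherth}

We also need the classical estimates for the Green function of a smooth domain \cite[Chapter I]{St}.

\begin{otherth}\label{TB}
The Green function of $\Omega$ with pole at the origin is at least a constant times $\dist(\cdot,\partial\Omega)$. The harmonic measure of $\Omega_\varepsilon$ at the origin is comparable to surface measure, uniformly for $0\le\varepsilon<1/2$.
\end{otherth}

\subsection{The tube}
From now on $k$ is a large integer, and
\[
\rho=k^{-1/(4m)},\qquad R=k^{-1/(2b)},\qquad\gamma=2m-2.
\]
Since $b>2m$, the ratio $R/\rho$ is a positive power of $k$. For fixed $\alpha\ge0$,
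\begin{equation}\label{N}
N(\alpha):=\int_\rho^Rt^{\alpha-\gamma-1}\,dt\asymp
\begin{cases}
\rho^{\alpha-\gamma},&\alpha<\gamma,\\
\log k,&\alpha=\gamma,\\
R^{\alpha-\gamma},&\alpha>\gamma.
\end{cases}
\end{equation}
Consider the tube
\[
T=\big\{(x,y):\ \rho/2<|x|<4R,\quad|y-x^m|<k^{-1/2}|x|^{-m}\big\}.
\]
As $\rho^{2m}=k^{-1/2}$, on $T$ we have
\[
|y^2-x^{2m}|\le2|x|^m|y-x^m|+|y-x^m|^2\le(2+4^m)k^{-1/2}.
\]
So $P\le C_0/k$ on $T$, where $C_0=4^{2b}+(2+4^m)^2$. Put
\[
w^*=\Big(1-\frac{C_0+1}{k},0,\dots,0\Big)\in\C^d.
\]
Then $T\times\{w^*\}$ and the two disks $\{(x,\pm x^m,w^*):|x|<4R\}$ lie in $\Omega$.

We localize near the tube with $w_1^k$, or with
\[
\psi_k(w)=\big(1+k(1-w_1)\big)^{-M},
\]
where $M$ is a fixed positive integer. The function $\psi_k$ is holomorphic near $\overline\Omega$. Since $1-|w_1|\ge1-\ell\ge P/2$ on $\overline\Omega$,
\begin{equation}\label{psi}
|\psi_k|\lesssim(1+kP)^{-M}\ \text{ on }\overline\Omega,\qquad\psi_k(w^*)=(C_0+2)^{-M}.
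\end{equation}

\subsection{Some integral estimates}

\begin{lemma}\label{L-int}
Let $0<p<\infty$ and $L\ge4$. For a Borel function $\Phi\ge0$ on $[0,\infty)$, put
\[
J(\Phi)=\int_0^\infty\frac{\Phi(t)\,t\,dt}{(\rho+t)^{2m}(1+t/R)^L}.
\]
Then, with constants independent of $\Phi$,
\begin{equation}\label{I1}
k^{-\nu}\int_\rho^R\Phi(t)\,t^{-\gamma-1}\,dt\lesssim\int\Phi(|x|)\,|w_1|^{kp}\,d\tau\lesssim k^{-\nu}J(\Phi).
\end{equation}
If $Mp\ge L+\nu+p$, then also
\begin{equation}\label{I2}
\int\Phi(|x|)\,(1+kP)^p\,|\psi_k|^p\,d\tau\lesssim k^{-\nu-1}J(\Phi).
\end{equation}
\end{lemma}

\begin{proof}
Let $dA$ be area measure in $\C$. We first show that
\begin{equation}\label{fibre}
\int_\C\frac{dA(y)}{(1+kP(x,y))^{L}}\lesssim\frac{1}{k\,(\rho+|x|)^{2m}(1+|x|/R)^L}.
\end{equation}
We have $(1+kP)^2\ge(1+k|y^2-x^{2m}|^2)(1+(|x|/R)^{2b})$. The second factor accounts for $(1+|x|/R)^{-L}$. For the first, the two-to-one substitution $u=k^{1/2}(y^2-x^{2m})$ gives
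\[
\int_\C\frac{dA(y)}{(1+k|y^2-x^{2m}|^2)^{2}}
=\frac1{2k^{1/2}}\int_\C\frac{dA(u)}{(1+|u|^2)^2\,|u+k^{1/2}x^{2m}|}
\lesssim\frac{k^{-1/2}}{1+k^{1/2}|x|^{2m}}.
\]
The last expression equals $k^{-1}(\rho^{2m}+|x|^{2m})^{-1}$, and \eqref{fibre} follows.

By \eqref{slice1} and Theorem \ref{TA}(ii), the middle term of \eqref{I1} is comparable to
\[
k^{1-\nu}\int_{\{P<1\}}\Phi(|x|)\,\ell^{kp+2\nu-2}\,dV(z).
\]
Now $\ell^{kp}\le e^{-kpP/2}\lesssim(1+kP)^{-L}$, so \eqref{fibre} gives the upper bound. On $T$ we have $\ell^{kp+2\nu-2}\gtrsim1$, and the section of $T$ over $x$ has area $\pi k^{-1}|x|^{-2m}$. This gives the lower bound.

Finally, Theorem \ref{TA}(iii) with $t=k\ell/(1+k)$ yields
\[
\int|\psi_k(\ell w)|^p\,d\tau_0(w)\lesssim k^{-\nu}\big(1+k(1-\ell)\big)^{\nu-Mp}\lesssim k^{-\nu}(1+kP)^{-L-p}.
\]
Hence \eqref{I2} follows from \eqref{slice1} and \eqref{fibre}.
\end{proof}

If $\Phi(t)=t^\alpha$ and $L>\alpha$, splitting the integral at $\rho$ and $R$ gives $J(\Phi)\lesssim\rho^{\alpha-\gamma}+N(\alpha)+R^{\alpha-\gamma}\lesssim N(\alpha)$. Therefore, for each fixed integer $j\ge0$ and for $M$ large enough,
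\begin{equation}\label{mono}
\|x^jw_1^k\|_p^p\asymp k^{-\nu}N(jp),\qquad\|x^j\psi_k\|_p^p\lesssim k^{-\nu-1}N(jp).
\end{equation}

The next lemma bounds a function on the core of the tube.

\begin{lemma}\label{L-res}
Let $0<p<\infty$ and $\rho\le t\le2R$. If $f$ is holomorphic on $\Omega\cap\{t/2<|x|<2t\}$, then
\[
\max_{|x|=t}|f(x,x^m,w^*)|^p\lesssim k^{\nu+1}\,t^\gamma\int_{\{P<1,\ t/2<|x|<2t\}}\|f_z\|^p_{X^p(\Bd)}\,\ell^{2\nu-2}\,dV(z).
\]
\end{lemma}

\begin{proof}
For $z\in T$ we have $\ell(z)\ge1-C_0/k\ge1/2$, and so $|w^*|/\ell(z)\le1-1/k$. Theorem \ref{TA}(i) gives
\[
|f(z,w^*)|^p\lesssim k^\nu\|f_z\|^p_{X^p(\Bd)}\,\ell(z)^{2\nu-2}.
\]
Let $|x_0|=t$. Apply the sub-mean value inequality to $|f(x,x^m,w^*)|^p$ on the disk $|x-x_0|<t/2$. Then, for each $x$ in this disk, apply it to $|f(x,y,w^*)|^p$ on the section of $T$ over $x$. The two averages contribute a factor comparable to $t^{-2}\cdot kt^{2m}=kt^\gamma$.
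\end{proof}

\section{Proof of Theorems \ref{MT1} and \ref{MT2}}\label{s3}

\subsection{Point evaluations}
For $\zeta\in\Omega$, let
\[
K_p(\zeta)=\sup\big\{|f(\zeta)|^p:\ f\in X^p,\ \|f\|_p\le1\big\}.
\]
This is finite, and it is bounded below because $X^p$ contains the constants. Let $\alpha_p$ be the distance from $\gamma$ to the nearest multiple of $p$ strictly below it, and $\beta_p$ the distance to the nearest multiple strictly above it. Put $\theta_p=1$ if $p$ is critical, and $\theta_p=0$ otherwise. Then $\alpha_p,\beta_p>0$ and
\begin{equation}\label{ab}
\alpha_p+\beta_p=(1+\theta_p)\,p.
\end{equation}
For $\rho\le t\le R$, define
\[
\kappa_p(t)=\frac{K_p(t,t^m,w^*)}{k^{\nu+1}\,t^\gamma}.
\]
Note that the denominator does not depend on $p$.

\begin{proposition}\label{P-K}
Let $0<p<\infty$. Uniformly for $\rho\le t\le R$,
\[
\kappa_p(t)\asymp\Big(\frac\rho t\Big)^{\alpha_p}+\Big(\frac tR\Big)^{\beta_p}+\frac{\theta_p}{\log k}.
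\]
\end{proposition}

\begin{proof}
Let $j_+=(\gamma+\beta_p)/p$. By \eqref{N}, the right-hand side is comparable to
\[
S(t)=\sum_{j=0}^{j_+}\frac{t^{jp-\gamma}}{N(jp)}.
\]
Testing with the functions $x^j\psi_k$, and using \eqref{psi} and \eqref{mono}, we get $\kappa_p(t)\gtrsim S(t)$.

For the converse, let $\|f\|_p\le1$ and write $\varphi(x)=f(x,x^m,w^*)=\sum_jc_jx^j$ for $|x|<4R$. Let $\varphi^*(s)=\max_{|x|=s}|\varphi(x)|$. Lemma \ref{L-res} and \eqref{slice2} give
\[
\int_\rho^R\varphi^*(s)^p\,s^{-\gamma-1}\,ds\lesssim k^{\nu+1},\qquad\varphi^*(2R)^p\lesssim k^{\nu+1}R^\gamma.
\]
For the first estimate we used Fubini's theorem: for fixed $x\neq 0$, the set of $s$ with $s/2<|x|<2s$ has measure $\log4$ with respect to $ds/s$. By Cauchy's inequality, $|c_j|s^j\le\varphi^*(s)$. Hence $|c_j|^p\lesssim k^{\nu+1}/N(jp)$ for every $j$. Also, for $t\le R$,
\[
\Big(\sum_{j\ge j_+}|c_j|\,t^j\Big)^p\lesssim\Big(\frac tR\Big)^{j_+p}\varphi^*(2R)^p\lesssim k^{\nu+1}\,\frac{t^{j_+p}}{N(j_+p)}.
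\]
Adding the finitely many terms with $j<j_+$, we obtain $|\varphi(t)|^p\lesssim k^{\nu+1}t^\gamma S(t)$.
\end{proof}

Since $R/\rho$ is a positive power of $k$, we can read off the behavior at the two ends of the tube and in its middle.

\begin{coro}\label{C-K}
Let $0<p<\infty$.
\begin{itemize}
\item[(i)] If $A\ge1$ and $k$ is large enough depending on $A$, then $\kappa_p(A\rho)\asymp A^{-\alpha_p}$ and $\kappa_p(R/A)\asymp A^{-\beta_p}$, with constants independent of $A$.
\item[(ii)] If $p$ is critical, then $\kappa_p(\sqrt{\rho R})\asymp1/\log k$. Otherwise $\kappa_p(\sqrt{\rho R})\lesssim k^{-c}$ for some $c>0$.
\end{itemize}
\end{coro}

\subsection{Proof of Theorem \ref{MT1}}
We claim that $K_{p_2}/K_{p_1}$ is unbounded on $\Omega$. Suppose it is bounded. Then $\kappa_{p_2}\lesssim\kappa_{p_1}$, and Corollary \ref{C-K}(ii) gives $\theta_{p_2}\le\theta_{p_1}$. Letting $A\to\infty$ in Corollary \ref{C-K}(i) gives $\alpha_{p_2}\ge\alpha_{p_1}$ and $\beta_{p_2}\ge\beta_{p_1}$. By \eqref{ab},
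\[
(1+\theta_{p_2})\,p_2\ge(1+\theta_{p_1})\,p_1\ge(1+\theta_{p_2})\,p_1.
\]
Thus $p_2\ge p_1$ and $\theta_{p_2}\le\theta_{p_1}$, contrary to the hypothesis. This proves the claim.

Choose points $\zeta_i\in\Omega$ with $K_{p_2}(\zeta_i)^\lambda\ge4^iK_{p_1}(\zeta_i)^\lambda$, and let
\[
\mu=\sum_{i\ge1}2^{-i}K_{p_1}(\zeta_i)^{-\lambda}\,\delta_{\zeta_i}.
\]
This is a finite measure, and $\int|f|^{\lambda p_1}\,d\mu\le\|f\|_{p_1}^{\lambda p_1}$ for all $f\in X^{p_1}$. On the other hand, for every $i$,
\[
\sup_{\|f\|_{p_2}\le1}\int|f|^{\lambda p_2}\,d\mu\ge2^{-i}K_{p_1}(\zeta_i)^{-\lambda}K_{p_2}(\zeta_i)^\lambda\ge2^i.
\]
So the embedding $X^{p_2}\to L^{\lambda p_2}(\mu)$ is unbounded.\qed

\subsection{Proof of Theorem \ref{MT2}}
Suppose that every $f\in X^r$ has such a representation. Then for each $f\in X^r$ there is a constant $C_f$ with $|f|\le C_fK_p^{1/p}K_q^{1/q}$ on $\Omega$. The space $X^r$ is a complete quasinormed space on which point evaluations are continuous, so the uniform boundedness principle gives $K_r^{1/r}\lesssim K_p^{1/p}K_q^{1/q}$. Since $1/r=1/p+1/q$, the normalizing factors cancel and
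\begin{equation}\label{kk}
\kappa_r^{1/r}\lesssim\kappa_p^{1/p}\,\kappa_q^{1/q}.
\end{equation}
By Corollary \ref{C-K}(i),
\[
\frac{\alpha_r}r\ge\frac{\alpha_p}p+\frac{\alpha_q}q,\qquad\frac{\beta_r}r\ge\frac{\beta_p}p+\frac{\beta_q}q.
\]
Adding these and using \eqref{ab}, we get $1+\theta_r\ge2+\theta_p+\theta_q$. So $r$ is critical, while $p$ and $q$ are not. But then \eqref{kk} fails at $t=\sqrt{\rho R}$ for large $k$, by Corollary \ref{C-K}(ii).\qed

\section{Proof of Theorem \ref{MT3}}\label{s4}

Let $\Pi$ be the orthogonal projection of $L^2(\tau)$ onto $X^2$. In this section norms are taken in $L^p(\tau)$, and $p'$ is the exponent conjugate to $p$. Put
\[
e_k=x^{m-1}w_1^k,\qquad u_k=|e_k|^{p'-2}e_k,
\]
with $u_k=0$ where $e_k=0$. The function $u_k$ is bounded, and $u_k\circ g=\xi^{m-1}\eta_1^k\,u_k$ for $g\in G$. The action of $G$ preserves $\tau$ and $X^2$, so it commutes with $\Pi$. Hence the holomorphic function $\Pi u_k$ obeys the same transformation rule. By Lemma \ref{L-char} it is a multiple of $e_k$, and therefore
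\[
\Pi u_k=\frac{\langle u_k,e_k\rangle}{\|e_k\|_2^2}\,e_k.
\]
Since $\langle u_k,e_k\rangle=\|e_k\|_{p'}^{p'}$ and $\|u_k\|_p=\|e_k\|_{p'}^{p'-1}$, we obtain
\begin{equation}\label{ratio}
\frac{\|\Pi u_k\|_q}{\|u_k\|_p}=\frac{\|e_k\|_{p'}\,\|e_k\|_q}{\|e_k\|_2^2},\qquad0<q<\infty.
\end{equation}
Now $m-1=\gamma/2$, so \eqref{mono} and \eqref{N} give $\|e_k\|_2^2\asymp k^{-\nu}\log k$ and
\begin{equation}\label{ek}
\|e_k\|_q\asymp
\begin{cases}
k^{-\nu/q}\,\rho^{\gamma(1/2-1/q)},&q<2,\\
k^{-\nu/q}\,R^{\gamma(1/2-1/q)},&q>2.
\end{cases}
\end{equation}
One of $p,p'$ is greater than $2$ and the other is smaller. Hence
\begin{equation}\label{blow}
\frac{\|e_k\|_{p'}\,\|e_k\|_p}{\|e_k\|_2^2}\asymp\frac{(R/\rho)^{\gamma|1/2-1/p|}}{\log k}.
\end{equation}
The numerator on the right is a positive power of $k$, so $\Pi$ is unbounded on $L^p(\tau)$. The exponent of $k$ in \eqref{ek} depends continuously on $q$. Thus \eqref{ratio} still tends to infinity when $q<p$ is close enough to $p$.\qed

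\medskip
The same functions show that the spaces $X^p$ do not form a complex interpolation scale. Averaging over $G$ as in Lemma \ref{L-char} is a contraction on $X^q$ for $q\ge1$. So the functional that takes the Taylor coefficient of $e_k$ has norm comparable to $\|e_k\|_q^{-1}$ on $X^q$. If $X^2$ were equal to $[X^p,X^{p'}]_{1/2}$ for some $p\neq2$, we would get $\|e_k\|_p\|e_k\|_{p'}\lesssim\|e_k\|_2^2$, against \eqref{blow}.

\section{Proof of Theorem \ref{MT4}}\label{s5}

In this section $\tau=\sigma$ and $\nu=d$. Put
\[
a=a(k)=\sqrt{\rho R},\qquad B(k)=k^{-d}a^{-\gamma}.
\]
Since $\rho\le a\le1$, we have $k^{-d}\le B(k)\le k^{-1/2}$. We need two consequences of \eqref{I1}. The upper bound with $p=1$ gives, as $\gamma\ge2$,
\begin{equation}\label{Z1}
\frac1a\int_{\partial\Omega\cap\{|x|>a\}}|xw_1^k|\,d\sigma\lesssim\frac{k^{-d}}a\int_a^\infty t^{-\gamma}\,dt\lesssim B(k).
\end{equation}
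The lower bound with $p=\gamma$ gives
\begin{equation}\label{Z2}
\int_{\partial\Omega\cap\{|x|<a\}}|xw_1^k|^\gamma\,d\sigma\gtrsim\frac{\log k}{k^d},\qquad
\int_{\partial\Omega\cap\{|x|>a\}}|xw_1^k|^\gamma\,d\sigma\gtrsim\frac{\log k}{k^d}.
\end{equation}

\subsection{The hypersurface}
For $j\ge j_0$, with $j_0$ large, let
\[
k_j=2^{j^3},\qquad a_j=a(k_j),\qquad B_j=B(k_j),\qquad s_j=\big\lceil j^{-2}B_j^{-1}\big\rceil.
\]
Then $s_j\le k_j^d+1$ and
\begin{equation}\label{Z3}
s_jB_j\ge j^{-2},\qquad\sum_js_jB_j<\infty.
\end{equation}
Choose distinct real numbers $c_{j,1},\dots,c_{j,s_j}\in[a_j,2a_j]$, and define
\[
f_0=\prod_{j\ge j_0}\ \prod_{i=1}^{s_j}\Big(1-\frac{xw_1^{k_j}}{c_{j,i}}\Big).
\]
The product converges locally uniformly in $\Omega$, because $|w_1|<1$ there and $s_j/a_j$ grows at most like a power of $k_j$. The factors are distinct irreducible polynomials. So the zero divisor of $f_0$ is a hypersurface $Z$ with multiplicity one, and $0\notin Z$.

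\subsection{The Blaschke condition}
Let $a\le c\le2a$, let $u=\log|1-xw_1^k/c|$, and let $Z'=\Omega\cap\{xw_1^k=c\}$. The function $u$ is subharmonic on $\C^n$ and $u(0)=0$. In $\Omega$, its Laplacian is a constant multiple of $\mathcal H^{2n-2}$ restricted to $Z'$. Let $\omega_0$ be the harmonic measure of $\Omega$ at the origin. The Poisson--Jensen formula and Theorem \ref{TB} give
\[
\int_{Z'}\dist(\zeta,\partial\Omega)\,d\mathcal H^{2n-2}(\zeta)\lesssim\int_{\partial\Omega}u\,d\omega_0
=\int_{\partial\Omega}\log^+\frac{|xw_1^k|}{c}\,d\omega_0.
\]
The equality holds because $\omega_0$ is invariant under rotations of $w_1$. The last integrand vanishes for $|x|\le a$ and is at most $|xw_1^k|/a$ elsewhere. By Theorem \ref{TB} and \eqref{Z1}, the integral is $O(B(k))$. Summing over the factors of $f_0$ and using \eqref{Z3}, we see that $Z$ satisfies \eqref{Bl}.

\subsection{The obstruction}
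Suppose that $f\in\mathcal N(\Omega)$ has zero divisor $Z$. As $\Omega$ is simply connected, $f=f_0e^h$ with $h$ holomorphic. Since $\log|f|$ is subharmonic and $f(0)\ne0$, Theorem \ref{TB} shows that
\[
C_f:=\sup_{0<\varepsilon<1/2}\int_{\partial\Omega_\varepsilon}\big|\log|f|\big|\,d\sigma<\infty.
\]
Fix $j$, write $k=k_j$ and $a=a_j$, and consider
\[
F(\zeta)=\int_G\log|f(g\zeta)|\,(\xi\eta_1^k)^{-\gamma}\,dg.
\]
We compute $F$. For $v\in\C$,
\[
\phi(v):=\int_\T\log|1-\xi v|\,\xi^{-\gamma}\,\frac{|d\xi|}{2\pi}=
\begin{cases}
-v^\gamma/(2\gamma),&|v|\le1,\\
-\bar v^{-\gamma}/(2\gamma),&|v|\ge1.
\end{cases}
\]
In particular $|\phi(v)|\le|v|$. A factor of $f_0$ with $k_{j'}\ne k$ depends on $g$ only through $\xi\eta_1^{k_{j'}}$, so it contributes nothing to $F$. Since $0<\gamma<2m$, Lemma \ref{L-char} shows that $\operatorname{Re}h$ contributes a multiple of $(xw_1^k)^\gamma$. Thus, for some constant $A$,
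\[
F=A\,(xw_1^k)^\gamma+\sum_{i=1}^{s_j}\phi\Big(\frac{xw_1^k}{c_{j,i}}\Big).
\]
This function is continuous on $\overline\Omega$. The group $G$ preserves surface measure on each $\partial\Omega_\varepsilon$, so letting $\varepsilon\to0$ gives $\int_{\partial\Omega}|F|\,d\sigma\le C_f$.

Where $|x|<a$, we have $F=(A-D)(xw_1^k)^\gamma$, with
\[
D=\frac1{2\gamma}\sum_{i=1}^{s_j}c_{j,i}^{-\gamma}\asymp s_j\,a^{-\gamma}.
\]
By \eqref{Z2}, $|A-D|\,k^{-d}\log k\lesssim C_f$. Where $|x|>a$, we use $|A|\,|xw_1^k|^\gamma\le|F|+s_j|xw_1^k|/a$. By \eqref{Z1} and \eqref{Z2}, $|A|\,k^{-d}\log k\lesssim C_f+s_jB_j$. Adding the two estimates gives
\[
s_jB_j\log k_j\lesssim C_f+s_jB_j,
\]
with a constant independent of $j$. By \eqref{Z3}, the right-hand side is bounded, while the left-hand side is at least $j\log2$. This contradiction proves the theorem.\qed

\section{Proof of Theorem \ref{MT5}}\label{s6}

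In this section $\tau$ is Lebesgue measure on $\Omega$ and $\nu=d+1$. We take $M$ large, and $1/p=0$ if $p=\infty$.

\subsection{The data}
Fix a smooth function $\chi$ on $\C$ with $\chi(x)=0$ for $|x|\le1$ and $\chi(x)=1$ for $|x|\ge2$. Let
\[
v_k=\chi\Big(\frac x\rho\Big)\,\frac yx\,\psi_k(w),\qquad\omega_k=\db v_k.
\]
The form $\omega_k$ is smooth and $\db$-closed near $\overline\Omega$, and it is supported where $\rho\le|x|\le2\rho$. On its support, since $\rho^m=k^{-1/4}$,
\[
|y|\le|x|^m+|y^2-x^{2m}|^{1/2}\le(2\rho)^m+P^{1/4}\lesssim\rho^m(1+kP).
\]
Therefore
\[
|\omega_k|\lesssim\rho^{-2}|y|\,|\psi_k|\lesssim\rho^{m-2}(1+kP)\,|\psi_k|.
\]
For $p=\infty$ we apply \eqref{psi}. For $p<\infty$ we apply \eqref{I2} with $\Phi$ the indicator of $[0,2\rho]$, for which $J(\Phi)\lesssim\rho^{-\gamma}$. In both cases
\begin{equation}\label{D1}
\|\omega_k\|_p\lesssim\rho^{m-2}\big(k^{-\nu-1}\rho^{-\gamma}\big)^{1/p}.
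\end{equation}

\subsection{A lower bound for all solutions}
Let $u\in L^p(\Omega)$ satisfy $\db u=\omega_k$ in the sense of distributions. Then $h=v_k-u$ is holomorphic on $\Omega$, and so $u$ is smooth. For a function $f$ on $\Omega$, put
\[
Df(x)=f(x,x^m,w^*)-f(x,-x^m,w^*),\qquad|x|<4R.
\]
The function $Dh$ is holomorphic and $Dh(x)=O(|x|^m)$ at the origin. Hence its Taylor coefficient of order $m-1$ vanishes. On the other hand, $Dv_k(x)=2\psi_k(w^*)\,x^{m-1}$ for $|x|\ge2\rho$. As $R>4\rho$ for large $k$, it follows that
\[
\int_\T Du(R\xi)\,\xi^{1-m}\,\frac{|d\xi|}{2\pi}=2\psi_k(w^*)\,R^{m-1}.
\]
By \eqref{psi}, there are a point $x$ with $|x|=R$ and a choice of sign such that
\[
|u(x,\pm x^m,w^*)|\gtrsim R^{m-1}.
\]
If $p=\infty$, this is the bound we need. If $p<\infty$, note that $u$ is holomorphic where $|x|>2\rho$, and apply Lemma \ref{L-res} with $t=R$ to $u(x,\pm y,w)$. In both cases
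\begin{equation}\label{D2}
\|u\|_p\gtrsim R^{m-1}\big(k^{-\nu-1}R^{-\gamma}\big)^{1/p}.
\end{equation}

\subsection{Conclusion}
By \eqref{D1} and \eqref{D2}, every solution of $\db u=\omega_k$ satisfies
\begin{equation}\label{D3}
\frac{\|u\|_p}{\|\omega_k\|_p}\gtrsim\rho\,\Big(\frac R\rho\Big)^{(m-1)(1-2/p)}=k^\delta,
\end{equation}
where
\[
\delta=\frac1{4m}\Big[(m-1)\Big(1-\frac2p\Big)\Big(1-\frac{2m}b\Big)-1\Big].
\]
Condition \eqref{cond} says that $\delta>0$. For example, if $m=3$, $b=13$ and $p=\infty$, the form is $O(k^{-1/12})$, while every solution has supremum at least a constant times $k^{-1/13}$.

Let $Y$ be the Banach space of $\db$-closed $(0,1)$-forms with coefficients in $L^p(\Omega)$. The space $\{u\in L^p(\Omega):\db u\in Y\}$ is complete in the graph norm. If $\db$ mapped it onto $Y$, the open mapping theorem would give solutions with $\|u\|_p\le C\|\omega\|_Y$ for all $\omega\in Y$. This contradicts \eqref{D3}, and the first assertion follows.

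Finally, let $p=\infty$. The first derivatives of the coefficient of $\omega_k$ are $O(k\rho^{m-2})$ on $\overline\Omega$. Indeed, differentiating in $x$ or $\bar x$ costs a factor $\rho^{-1}\le k$, differentiating in $w_1$ costs a factor $k$, and differentiating in $y$ replaces $y$ by $1\le k\rho^m$. Together with \eqref{D1}, this gives $\|\omega_k\|_{C^\alpha(\overline\Omega)}\lesssim k^\alpha\rho^{m-2}$ for $0<\alpha<1$. Take $0<\alpha<\delta$, and let $Y$ now be the space of $\db$-closed $(0,1)$-forms with coefficients in $C^\alpha(\overline\Omega)$. By \eqref{D2}, every solution of $\db u=\omega_k$ has $\|u\|_\infty\gtrsim k^{\delta-\alpha}\|\omega_k\|_Y$. The open mapping theorem then gives a form in $Y$ with no bounded solution.\qed

\end{document}
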